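\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conj}{Strong regularity conjecture}

\newcommand{\m}{\mathfrak m}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\title{The extremal local cohomology of finite groups:\\
Benson's strong regularity conjecture\\ and a question of Linckelmann}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Symonds, the local cohomology $H^{i,j}_\m H^*(G,k)$ of the
cohomology ring of a finite group vanishes for $i+j>0$. We compute it on the
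line $i+j=0$ for every finite group, and likewise for the Hochschild cohomology
of every block. This decides for which groups Benson's strong regularity
conjecture holds. The conjecture is false at every prime. It fails for
$GL_n(q)$ in defining characteristic whenever $n\ge6$, and the smallest
counterexamples have order $2^8$ for $p=2$ and $p^7$ for odd $p$. We also answer
a question of Linckelmann: in every characteristic there are separably
equivalent symmetric algebras whose Hochschild cohomology rings have regularity
zero and arbitrarily large regularity, respectively. Finally, we show that
Symonds' theorem fails for finite group schemes.
\end{abstract}

\section{Introduction}

Let $k$ be a field and $R$ a finitely generated graded-commutative $k$-algebra
with $R^0$ finite-dimensional. For a finitely generated graded $R$-module $N$,
let $H^{i,j}_\m N$ be the degree $j$ part of its $i$th local cohomology with
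respect to the ideal $\m$ of elements of positive degree. We call $i+j$ the
\emph{total degree}. The Castelnuovo--Mumford regularity is
\[
\reg N=\max\{i+j : H^{i,j}_\m N\neq0\}.
\]

\subsection*{What was known}

Let $k$ have characteristic $p$, and let $G$ be a finite group of $p$-rank $r$.
Benson \cite{Be} conjectured that $\reg H^*(G,k)=0$, and Symonds \cite{Sy}
proved it. On the line $i+j=0$, the ``last survivor'' of Benson and Carlson
\cite{BC} shows that $H^{r,-r}_\m H^*(G,k)\ne0$. The strong form of Benson's
conjecture says that the rest of this line is zero; see \cite[p.~175]{Be},
\cite[Conjecture 8.12]{Ku} and \cite[Conjecture 7.1]{GK}.

\begin{conj}
$H^{i,-i}_\m H^*(G,k)=0$ for all $i<r$.
\end{conj}

By Symonds' theorem and \cite[Corollary 4.7]{Be}, this is equivalent to the
existence of a very strongly quasi-regular system of parameters in $H^*(G,k)$.
Benson proved it when the dimension and depth of $H^*(G,k)$ differ by at most
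two \cite[Theorem 1.5]{Be}. Green and King verified it by computer for all
groups of order less than $256$ \cite{Gr,GK}. Symonds' work shows that it can
fail only when $i$ is the rank of a maximal elementary abelian subgroup. Cameron
\cite{Ca} records this, lists the conjecture as open, and proves sharper
vanishing in a range for iterated wreath products.

Kessar and Linckelmann \cite{KL} deduced from Symonds' theorem that
$\reg HH^*(B)=0$ for every block $B$ of a finite group. A block is separably
equivalent to the group algebra of its defect group. Linckelmann asked whether
the regularity of the Hochschild cohomology of symmetric algebras is always
invariant under separable equivalence. This is the stated motivation for
\cite{Li}; see Remark 1.3 there.

\subsection*{What is new}

Let $E\le G$ be an elementary abelian $p$-subgroup of rank $i$. The space
$H^{i,-i}_\m H^*(E,k)$ is one-dimensional and has a canonical generator
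(Section~\ref{s:prelim}). Write $[E]\in H^{i,-i}_\m H^*(G,k)$ for its image
under transfer. Let $\cA_{\ge j}(G)$ be the poset of elementary abelian
$p$-subgroups of rank at least $j$. It contains the trivial subgroup if $j\le0$.

\begin{mainthm}\label{A}
For every finite group $G$ and every $i\ge0$, the vector space
$H^{i,-i}_\m H^*(G,k)$ is spanned by the classes $[E]$ with $E$ of rank $i$,
subject to exactly the following relations:
\begin{enumerate}
\item $[E]=[E']$ if $E$ and $E'$ are conjugate;
\item $[E]=[E']$ if $E\cap E'$ has rank $i-1$;
\item $[E]=0$ if $E$ is not a maximal elementary abelian subgroup.
\end{enumerate}
Its dimension is the number of $G$-orbits of those connected components of
$\cA_{\ge i-1}(G)$ in which the largest rank is exactly $i$.
\end{mainthm}

So the strong regularity conjecture holds for $G$ if and only if every
elementary abelian subgroup of rank $i<r$ is connected in $\cA_{\ge i-1}(G)$ to
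one of larger rank.

\begin{mainthm}\label{B}
The strong regularity conjecture is false for every prime $p$.
\begin{enumerate}
\item Let $q$ be a power of $p$. Suppose that $n\ge6$, or that $n\ge4$ and
$q>p$. The conjecture fails for $GL_n(q)$, for every subgroup of $GL_n(q)$
containing the upper unitriangular group, and for the simple group $PSL_n(q)$.
\item It fails for a group of order $2^8$. For odd $p$ it fails for a group of
order $p^7$ and rank $5$.
\item It holds if the $p$-rank of $G$ is at most $4$. It also holds if the Sylow
$p$-subgroups of $G$ have order less than $2^8$ for $p=2$, or less than $p^7$
for odd $p$.
\end{enumerate}
\end{mainthm}

Part (3) gives a proof of the theorem of Green and King without a computer.
Part (2) shows that their bound is optimal.

Next let $b$ be a block idempotent of $kG$. For a $p$-subgroup $D$, let
$\Br_D:kG\to kC_G(D)$ be the linear map that deletes the group elements outside
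$C_G(D)$. On $D$-fixed points it is an algebra homomorphism, the Brauer
homomorphism. Put $Z_D=Z(kC_G(D)\Br_D(b))$.

\begin{mainthm}\label{C}
The dual of $H^{i,-i}_\m HH^*(kGb)$ is isomorphic to the space of $G$-invariant
families $(z_E\in Z_E)$, indexed by the elementary abelian $p$-subgroups $E$ of
rank $i$, such that
\begin{enumerate}
\item[(a)] $\Br_{E'}(z_E)=0$ for every elementary abelian $E'>E$;
\item[(b)] for every elementary abelian $D$ of rank $i-1$ there is $z\in Z_D$
with $\Br_E(z)=z_E$ for all $E>D$ of rank $i$.
\end{enumerate}
\end{mainthm}

If $i$ is the rank of a defect group, the family $z_E=\Br_E(b)$ recovers the
nonvanishing proved in \cite{KL}.

The last two theorems show that regularity zero does not persist beyond finite
groups and their blocks. The first answers Linckelmann's question.

\begin{mainthm}\label{D}
Let $k$ be an algebraically closed field of any characteristic and $n$ an
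integer. There are separably equivalent symmetric $k$-algebras $A$ and $B$, with
finitely generated Hochschild cohomology rings of Krull dimension $3$, such that
\[
\reg HH^*(A)=0,\qquad \reg HH^*(B)\ge n .
\]
\end{mainthm}

\begin{mainthm}\label{E}
Over any field $k$ of characteristic $p>0$ there are unipotent finite group
schemes $\mathcal G$ of height one with $\reg H^*(\mathcal G,k)$ arbitrarily
large.
\end{mainthm}

The proof of Theorem~\ref{A} uses the tools of Symonds' proof, namely Quillen's
flag space \cite{Qu} and Duflot's filtration by isotropy rank \cite{Du}. That
this filtration has Cohen--Macaulay layers, and so computes local cohomology, is
developed by Cameron \cite{Ca} and by Allday, Franz and Puppe \cite{AFP}. We
prove the version we need. The additional step is to apply Greenlees' spectral
sequence to two adjacent layers. This embeds the extremal local cohomology in a
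relative $H_0$, which can be computed group-theoretically.

\section{Preliminaries}\label{s:prelim}

We use the following standard facts; see \cite{BH}.
\begin{itemize}
\item If $R'\to R$ is a map of graded algebras as above and the $R$-module $N$
is finitely generated over $R'$, then its local cohomology is the same over
both rings.
\item If $R^0=k$ and $N\neq0$, the least and greatest $i$ with $H^i_\m N\ne0$
are the depth and the dimension of $N$.
\item A module of depth at least $b$ has no nonzero submodule of dimension less
than $b$.
\end{itemize}

In Sections \ref{s:prelim}--\ref{s:blocks}, $k$ has characteristic $p$. Let $C$
be a bounded complex of finitely generated $kG$-modules. Chain complexes are
regarded as cochain complexes by $C^{-q}=C_q$. The hypercohomology $H^*(G,C)$ is
finitely generated over $H^*(G,k)$, by the Evens--Venkov theorem. Put
\[
\cH^{i,j}(C)=H^{i,j}_\m H^*(G,C),\qquad T^i(C)=\cH^{i,-i}(C).
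\]
Greenlees' spectral sequence \cite{Gl} is natural in $C$ and has the form
\begin{equation}\label{ss}
E_2^{i,j}=\cH^{i,j}(C)\Longrightarrow H_{-i-j}(G,C),\qquad
d_s:E_s^{i,j}\to E_s^{i+s,\,j-s+1}.
\end{equation}

It is usually stated for modules, so we recall a construction that applies to
complexes. Let $I$ be an injective and $P$ a projective resolution of $k$. The
complex $I$ is the tensor unit of the homotopy category of complexes of
injective $kG$-modules \cite{BK}. Choose parameters $\zeta_1,\dots,\zeta_r$ of
even degree in $H^*(G,k)$. Let $I_a$ be the mapping telescope of $\zeta_a$ on
$I$, and let $K$ be the tensor product of the fibres of the maps $I\to I_a$.
Filter $K$ by the number of factors $I_a$. This gives a finite filtration of
$(K\otimes C)^G$ whose $E_1$-page is the \v Cech complex of $H^*(G,C)$.

Each $I_a$ is acyclic, so $P\otimes I_a$ is contractible and
$P\otimes K\simeq P$. On the other hand, $K$ is the homotopy colimit over $n$ of
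the tensor products of the fibres of $\zeta_1^n,\dots,\zeta_r^n$. Since the
$\zeta_a$ are parameters, these are homotopy equivalent to bounded complexes of
projectives \cite{BC}. Hence $P\otimes K\simeq K$. Thus $K\simeq P$, and the
norm identifies $(P\otimes C)^G$ with $(P\otimes C)_G$. This gives \eqref{ss}.

The following is immediate from \eqref{ss}.

\begin{lemma}\label{edge}
On complexes $C$ with $\cH^{l,*}(C)=0$ for $l>i$ there is a natural edge map
\[
\varepsilon:\cH^{i,j}(C)\to H_{-i-j}(G,C).
\]
It is injective if $\cH^{l,*}(C)=0$ for $l\notin\{i-1,i\}$, and bijective if
$\cH^{l,*}(C)=0$ for $l\ne i$.\qed
\end{lemma}

Let $E\le G$ be elementary abelian of rank $i$. Then
$H^*(G,k[G/E])=H^*(E,k)$ is Cohen--Macaulay of dimension $i$, so
\[
\varepsilon:T^i(k[G/E])\to H_0(G,k[G/E])=k
\]
is bijective. The canonical generator is $\omega_E=\varepsilon^{-1}(1)$. For a
finitely generated $kG$-module $L$ and $x\in L^E$, let $[E,x]\in T^i(L)$ be the
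image of $\omega_E$ under the map $k[G/E]\to L$, $gE\mapsto gx$. For $L=k$ and
$x=1$ this map induces the transfer, so $[E,1]=[E]$.

\section{Proof of Theorem \ref{A}}

We prove a version with permutation coefficients, which is needed for blocks.

\begin{theorem}\label{perm}
Let $X$ be a finite $G$-set and $i\geq 0$. Then $T^i(kX)$ is spanned by the
classes $[E,x]$, with $E$ elementary abelian of rank $i$ and $x\in X^E$, subject
to exactly these relations:
\begin{enumerate}
\item[\rm(R1)] $[gEg^{-1},gx]=[E,x]$ for $g\in G$;
\item[\rm(R2)] $[E,x]=[E',x]$ if $E,E'\le G_x$ and $E\cap E'$ has rank $i-1$;
\item[\rm(R3)] $[E,x]=0$ if $E$ is not maximal elementary abelian in $G_x$.
\end{enumerate}
\end{theorem}

\subsection*{Step 1: the flag space}

Embed $G$ in a unitary group $U=U(n)$. Let $S\cong(\mathbb Z/p)^n$ be the group
of diagonal matrices $s$ with $s^p=1$, and put $F=U/S$. All stabilizers of $G$
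on $F$ are elementary abelian. Every elementary abelian $p$-subgroup of $G$ is
diagonalizable, and so has a fixed point on $F$.

Let $G\times S$ act on $U$ by $(g,s)u=gus^{-1}$. Choose an equivariant
triangulation \cite{Il}, and subdivide it so that an element preserving a
simplex fixes that simplex pointwise. Let $S$ act trivially on $X$, and put
\[
\tilde Y=X\times U,\qquad Y=\tilde Y/S=X\times F,\qquad M=G\backslash\tilde Y .
\]
Each of $G$ and $S$ acts freely on $\tilde Y$. The quotient $Y$ is a finite
$G$-CW complex and $M$ is a finite $S$-CW complex. Write $C(-)$ for cellular
chains over $k$.

Quillen \cite[\S6]{Qu} showed that the restriction $H^*_G(F;k)\to H^*(F;k)$ is
surjective. Lifting a basis of $H^*(F;k)$ gives an isomorphism
$\bigoplus_qH^q(F;k)[-q]\to C^*(F)$ in the derived category of $kG$, where $G$
acts trivially on the source. Dualizing and tensoring with $kX$ gives
\begin{equation}\label{split}
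C(Y)\cong\bigoplus_{q\ge0}kX\otimes H_q(F;k)[q].
\end{equation}
Since $F$ is connected, the summand with $q=0$ is $kX$. The projection onto it
is induced by $Y\to X$.

\subsection*{Step 2: the rank filtration}

The stabilizer in $G\times S$ of a point of $\tilde Y$ projects isomorphically
onto the stabilizer in $G$ of its image in $Y$. It also projects isomorphically
onto the stabilizer in $S$ of its image in $M$. Let $\tilde Y_j$, $Y_j$ and
$M_j$ be the subcomplexes of points whose stabilizer has rank at least $j$. Thus
$Y_j=Y$ for $j\le0$ and $Y_j=\emptyset$ for $j>r$. For $a<c$ put
\[
N(a,c)=H^*(G,C(Y_a,Y_c)).
\]

\begin{lemma}\label{layer}
$H^l_\m N(j,j+1)=0$ for $l\ne j$.
\end{lemma}

\begin{proof}
The bounded complex $\tilde C=C(\tilde Y_j,\tilde Y_{j+1})$ consists of modules
that are free over $kS$ and over $kG$. The norm identifies invariants with
coinvariants for either group, so
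\[
N(j,j+1)\cong H^*(G\times S,\tilde C)\cong H^*(S,C(M_j,M_{j+1})).
\]
These isomorphisms are linear over $H^*(G,k)$ and $H^*(S,k)$ respectively. The
middle term is therefore an $H^*(G\times S,k)$-module that is finitely generated
over each of these two subrings. So we may compute its local cohomology over
$H^*(S,k)$.

The stabilizer of a cell is contained in the stabilizers of its faces, and $S$
is abelian. Hence $C(M_j,M_{j+1})=\bigoplus_A C_A$ as a complex of $kS$-modules.
Here $A$ runs over the subgroups of $S$ of rank $j$, and $C_A$ is spanned by the
cells with stabilizer $A$. Write $S=A\times A'$. Then $A$ acts trivially and
$A'$ acts freely on $C_A$, so
\[
H^*(S,C_A)\cong H^*(A,k)\otimes H^*\big((C_A)^{A'}\big).
\]
This is free of finite rank over $H^*(A,k)$, which is Cohen--Macaulay of
dimension $j$.
\end{proof}

\begin{lemma}\label{filt}
\begin{enumerate}
\item For $a<b<c$, the sequence $0\to N(b,c)\to N(a,c)\to N(a,b)\to0$ is exact.
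\item $H^{l,j}_\m N(a,c)=0$ unless $a\le l<c$ and $l+j\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $c-a$. For $c=a+1$, part (2) follows from Lemmas
\ref{layer} and \ref{edge}, because $H_q(G,C(Y_a,Y_{a+1}))=0$ for $q<0$.

Let $a<b<c$. By induction, $N(a,b)$ is zero or has dimension less than $b$, and
$N(b,c)$ is zero or has depth at least $b$. So the connecting homomorphism
$N(a,b)\to N(b,c)$ vanishes. This proves (1). The long exact sequence of local
cohomology then gives (2).
\end{proof}

Part (2) and \eqref{split} give $\cH^{l,j}(kX)=0$ for $l+j>0$, which is Symonds'
inequality.

\subsection*{Step 3: reduction to $H_0$}

Write $T^i(Y_a,Y_c)$ for $T^i(C(Y_a,Y_c))$, and similarly $T^i(Y_a)$. Consider
the maps
\begin{equation}\label{zig}
T^i(kX)\leftarrow T^i(Y)\leftarrow T^i(Y_{i-1})\to T^i(Y_{i-1},Y_{i+1})
\xrightarrow{\ \varepsilon\ }H_0(Y_{i-1},Y_{i+1};k)_G .
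\end{equation}
\begin{itemize}
\item The first is bijective by \eqref{split}, since
$T^i(kX[q])=\cH^{i,q-i}(kX)=0$ for $q>0$.
\item The second is bijective by Lemma~\ref{filt}, since $\cH^{i-1,*}$ and
$\cH^{i,*}$ vanish on $C(Y,Y_{i-1})$.
\item The third is bijective by Lemma~\ref{filt}, since $\cH^{i,*}$ and
$\cH^{i+1,-i}$ vanish on $C(Y_{i+1})$.
\item The fourth is defined and injective by Lemmas \ref{filt}(2) and
\ref{edge}.
\end{itemize}
So \eqref{zig} defines an injection
\[
\Phi:T^i(kX)\hookrightarrow H_0(Y_{i-1},Y_{i+1};k)_G .
\]

The map $T^i(Y_i,Y_{i+1})\to T^i(Y_{i-1},Y_{i+1})$ is onto, because $\cH^{i,*}$
vanishes on $C(Y_{i-1},Y_i)$. By naturality of $\varepsilon$, the image of
$\Phi$ lies in the span of the classes of the vertices of $Y_i$.

Let $E$ be elementary abelian of rank $i$, let $x\in X^E$, and let $y$ be a
vertex of $F^E$. The chain map $k[G/E]\to C(Y_{i-1})$, $gE\mapsto g(x,y)$, lifts
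the map $k[G/E]\to kX$ that defines $[E,x]$. By naturality of $\varepsilon$,
\begin{equation}\label{point}
\Phi([E,x])=\text{the class of the point }(x,y).
\end{equation}
Since $F^E$ is a subcomplex, \eqref{point} holds for every $y\in F^E$. Every
vertex of $Y_i$ is fixed by some $E$ of rank $i$. As $\Phi$ is injective, the
classes $[E,x]$ span $T^i(kX)$.

\subsection*{Step 4: the relations hold}

Relation (R1) follows from \eqref{point}. For (R3), suppose that $E<E'\le G_x$
with $E'$ elementary abelian. Choose $y\in F^{E'}$. Then $(x,y)\in Y_{i+1}$, so
$[E,x]=0$.

For (R2), let $D=E\cap E'$. The centralizer $L=C_U(D)$ is a product of unitary
groups, and it contains $E$ and $E'$. Choose $y=uS\in F^E$. Then $uSu^{-1}$ is
the group of elements of order dividing $p$ in a maximal torus of $L$.
Diagonalizing $E'$ within each factor of $L$, we find $c\in L$ with
$c^{-1}E'c\le uSu^{-1}$. So $cy\in F^{E'}$. A path from $1$ to $c$ in $L$ gives
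a path from $(x,y)$ to $(x,cy)$ in $\{x\}\times F^D\subseteq Y_{i-1}$. By
\eqref{point}, $[E,x]=[E',x]$.

\subsection*{Step 5: there are no other relations}

Let $\mathcal V$ be the vector space with generators $\langle E,x\rangle$ and
relations (R1)--(R3). Let $D\le G_x$ be elementary abelian of rank at least
$i-1$. Put $\lambda(D,x)=\langle E,x\rangle$, where $E\le G_x$ is any elementary
abelian subgroup of rank $i$ with $E\le D$ or $D\le E$. If there is no such $E$,
put $\lambda(D,x)=0$.

This is well defined, by (R2) if $\rk D=i-1$ and by (R3) if $\rk D>i$. In the
latter case $\lambda(D,x)=0$. If $D<D'$ are two such subgroups, then some $E$ is
comparable with both, so $\lambda(D,x)=\lambda(D',x)$.

It follows that the function $(x,y)\mapsto\lambda(G_{(x,y)},x)$ on $Y_{i-1}$ is
constant on each set $\{x\}\times F^D$ with $D$ as above. These finitely many
closed sets cover $Y_{i-1}$, so the function is locally constant. It vanishes on
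$Y_{i+1}$, and it is $G$-invariant by (R1). It therefore induces a linear map
\[
H_0(Y_{i-1},Y_{i+1};k)_G\to\mathcal V.
\]
By \eqref{point}, this map sends $\Phi([E,x])$ to $\langle E,x\rangle$. Hence
the surjection $\mathcal V\to T^i(kX)$ is injective. This proves
Theorem~\ref{perm}.\qed

\medskip
Taking $X$ to be a point gives the presentation in Theorem~\ref{A}. Composition
with $\lambda$ turns a linear form on $\mathcal V$ into a $G$-invariant function
on the components of $\cA_{\ge i-1}(G)$, supported on the components whose
largest rank is $i$. Conversely, every such function respects the three
relations. This gives the dimension formula.\qed

\section{Proof of Theorem \ref{B}}

Call a nontrivial elementary abelian $p$-subgroup $E\le G$ \emph{isolated} if,
for every subgroup $E_0$ of index $p$ in $E$, all elements of order $p$ in
$C_G(E_0)$ lie in $E$. If $E$ is isolated of rank $i$, then $E$ and its
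subgroups of index $p$ form a component of $\cA_{\ge i-1}(G)$. Thus
$H^{i,-i}_\m H^*(G,k)\ne0$ by Theorem~\ref{A}. For (1) and (2) it is therefore
enough to find an isolated subgroup of rank less than $r$.

\subsection*{Part (1)}

Write $n=a+b$ with $1\le a\le b$, and suppose that $q^a>p$. We claim that
\[
E_a=\left\{\begin{pmatrix}I_a&Z\\0&I_b\end{pmatrix}:
Z\in \mathrm{Mat}_{a\times b}(\F_q)\right\}
\]
is isolated in $GL_n(q)$. Suppose that
$g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ has order $p$ and
centralizes a subgroup of index $p$ in $E_a$. Then $CZ=0$ and $AZ=ZD$ for all
$Z$ in an additive subgroup of index $p$. So each of the $\F_q$-linear maps
$Z\mapsto CZ$ and $Z\mapsto AZ-ZD$ has image of order at most $p$.

The first map has rank $b\rk C$, so $C=0$. Then $A^p=I$ and $D^p=I$, so
$A=I+\alpha$ and $D=I+\delta$ with $\alpha$ and $\delta$ nilpotent. The second
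map is $Z\mapsto\alpha Z-Z\delta$. In a basis where $\delta$ is strictly
triangular, this map is block triangular with $b$ diagonal blocks $\alpha$. Its
rank is therefore at least $b\rk\alpha$. Symmetrically, its rank is at least
$a\rk\delta$. Since $q^b\ge q^a>p$, we get $\alpha=0$ and $\delta=0$. Thus
$g\in E_a$, proving the claim.

Take $a=2$ if $n\ge6$, and $a=1$ if $n\in\{4,5\}$ and $q>p$. Then $E_a$ is
isolated and has smaller order than $E_{\lfloor n/2\rfloor}$. Both lie in the
upper unitriangular group, and $E_a$ is isolated in every subgroup of $GL_n(q)$
containing it. Finally, $PSL_n(q)$ has the same mod $p$ cohomology as $SL_n(q)$.

\subsection*{Part (2)}

Let $W\cong(\mathbb Z/p)^2$ act on an elementary abelian $p$-group $V$. Suppose
that all nonidentity elements of $W$ have the same fixed subgroup $Z$, and that
$|V:Z|=p^3$. Put $G=V\rtimes W$ and $E=Z\times W$, so that $\rk E=\rk V-1$.

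A subgroup $E_0$ of index $p$ in $E$ is not contained in $Z$, so $C_V(E_0)=Z$.
Since $G=VE$, we get $C_G(E_0)=C_V(E_0)E=E$. Thus $E$ is isolated, and $G$ is a
counterexample. It remains to give such actions.

For $p=2$, take $V=\F_8\oplus\F_8$. Let $W\subset\F_8$ be an additive subgroup
of order $4$, acting by
\[
w\cdot(u,v)=(u+wv,\ v).
\]
Here $Z=\F_8\oplus0$ and $|G|=2^8$.

For odd $p$, take $V=\F_{p^2}\oplus\F_{p^2}\oplus\F_p$. Let $W=\F_{p^2}$ act by
\[
w\cdot(u,v,c)=(u+wv+\tfrac12w^2c,\ v+wc,\ c).
\]
Here $Z=\F_{p^2}\oplus0\oplus0$ and $|G|=p^7$. An elementary abelian subgroup
not contained in $V$ meets $V$ inside $Z$, and so has rank at most $4$. Hence
$G$ has rank $5$.

\subsection*{Part (3)}

Suppose that $H^{i,-i}_\m H^*(G,k)\ne0$ with $i<r$. By Theorem~\ref{A}, some $E$
of rank $i$ is not connected in $\cA_{\ge i-1}(G)$ to a subgroup of larger rank.
Choose a Sylow $p$-subgroup $P\ge E$ and an elementary abelian $V\le P$ of rank
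$i+1$.

A familiar argument from local group theory shows that $i\ge4$.
\begin{itemize}
\item If $i\le1$, then $E$ and $V$ are connected through the trivial subgroup.
\item If $i=2$, let $Z\le Z(P)$ have order $p$. The paths $D\le DZ\ge Z$, for
$D=E$ and $D=V$, connect $E$ and $V$.
\item If $i=3$, then $P$ is not cyclic, dihedral, semidihedral or generalized
quaternion. So it has a normal subgroup $N\cong(\mathbb Z/p)^2$
\cite[Theorem 5.4.10]{Go}. For $D=E$ and $D=V$ we have $|D:C_D(N)|\le p$. The
paths $D\ge C_D(N)\le C_D(N)N\ge N$ connect $E$ and $V$.
\end{itemize}
Hence $i\ge4$ and $r\ge5$. Moreover $\rk(E\cap V)\le i-2$, so
\[
|P|\ge|EV|\ge p^{i+3}\ge p^7 .
\]

It remains to exclude $|P|=2^7$. In this case $i=4$ and $|P:V|=4$. Choose
$V<Q<P$, and put $E_0=E\cap Q$. Then $\rk E_0\ge3$, so there is
$e\in E_0\setminus V$. An involution acting on $\F_2^5$ fixes a subspace of
dimension at least $3$, so $\rk C_V(e)\ge3$. Also
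$E_0=\langle e\rangle(E_0\cap V)$. Thus
\[
E\ge E_0\le\langle e\rangle C_V(e)\ge C_V(e)\le V
\]
is a path in $\cA_{\ge3}(G)$, a contradiction.\qed

\section{Proof of Theorem \ref{C}}\label{s:blocks}

Let $G$ act on $kG$ by conjugation. Then $HH^*(kGb)\cong H^*(G,kGb)$ as modules
over $H^*(G,k)$; see \cite{KL}. So we must compute the dual of $T^i(kGb)$.

First apply Theorem~\ref{perm} to $X=G$. To a linear form $\varphi$ on $T^i(kG)$
attach the family
\[
z_E=\sum_{x\in C_G(E)}\varphi([E,x])\,x^{-1}.
\]
Relation (R1) says that the family is $G$-invariant. In particular $z_E$ is
central in $kC_G(E)$. Relation (R3) is condition (a).

Relation (R2) says that, for $D$ of rank $i-1$ and $x\in C_G(D)$, the
coefficient of $x^{-1}$ in $z_E$ is the same for all $E>D$ centralizing $x$. Let
$z\in kC_G(D)$ have these common coefficients, with coefficient zero when there
is no such $E$. Then $\Br_E(z)=z_E$ for all $E>D$, and $z$ is central by
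invariance. Conversely, the existence of such a $z$ implies (R2). This proves
the theorem with $1$ in place of $b$.

The class $[E,l]$ is linear in $l\in(kG)^E$. If $l$ is the sum of an $E$-orbit
with stabilizer $D<E$, then the corresponding map $k[G/E]\to kG$ factors through
$k[G/D]$. Since $H^*(D,k)$ has dimension less than $i$, we get $[E,l]=0$. Hence,
for every $l\in(kG)^E$, the value $\varphi([E,l])$ is the coefficient of $1$ in
$z_E\Br_E(l)$.

Multiplication by $b$ is the projection of $kG$ onto $kGb$, and it sends $[E,l]$
to $[E,bl]$. Its transpose therefore sends $(z_E)$ to $(z_E\Br_E(b))$. The image
of this transpose is the space described in the theorem.\qed

\section{Proof of Theorem \ref{D}}

Here $k$ is algebraically closed. Symmetric algebras $A$ and $B$ are
\emph{separably equivalent} \cite{Li2} if there is an $A$-$B$-bimodule $M$,
finitely generated projective on each side, such that $A$ is a bimodule summand
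of $M\otimes_BM^\vee$ and $B$ is a bimodule summand of $M^\vee\otimes_AM$. Here
$M^\vee$ is the $k$-dual of $M$.

We construct a graded complete intersection $B$ for which $HH^*(B)$ has local
cohomology of large total degree. We then show that all local cohomology of
positive total degree has nonzero weight. Passing to a skew group algebra $A$
removes it.

\subsection*{The algebra $B$}

Choose $d\ge4$ with $d\equiv1\pmod3$. If $k$ has characteristic $p>0$, require
also $d\equiv1\pmod p$. Put
\[
u=d-3,\qquad e=u+d,\qquad\sigma=2e-2 .
\]
Then $d$ and $e$ are nonzero in $k$. Choose $\alpha\in k$ with $\alpha\ne0$,
$\alpha^2\ne1$ and $\alpha^2u\ne e$. The forms
\[
f=x^u(x^d+\alpha y^d),\qquad g=y^u(y^d+\alpha x^d)
\]
have degree $e$ and are coprime. Define
\[
R=k[x,y]/(f,g),\qquad B=R\otimes k[z]/(z^2).
\]
These are Artinian complete intersections, and hence symmetric algebras. The
socle of $R$ is $R_\sigma$. By Euler's identities $ef=xf_x+yf_y$ and
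$eg=xg_x+yg_y$ and the determinant formula for the socle \cite[\S2.3]{BH}, it is
spanned by $J=f_xg_y-f_yg_x$.

Give $x$ and $y$ \emph{weight} $1$, and give $z$ weight $-\sigma$. The socle of
$B$ then has weight $0$.

We use the standard description of the Hochschild cohomology of a complete
intersection $\Lambda=k[x_1,\dots,x_n]/(h_1,\dots,h_c)$, obtained from Tate's
resolution of the diagonal \cite{Ta}; see \cite{BR}. There are classes
$t_1,\dots,t_c\in HH^2(\Lambda)$ such that $HH^*(\Lambda)$, as a module over
$k[t_1,\dots,t_c]$, is the cohomology of the Koszul complex
\[
\Lambda[t_1,\dots,t_c]\otimes{\textstyle\bigwedge}(\theta_1,\dots,\theta_n),
\qquad
\partial\theta_i=\sum_jt_j\frac{\partial h_j}{\partial x_i}.
\]
Here $\theta_i$ has degree $1$. The weights of $\theta_i$ and $t_j$ are the
negatives of the weights of $x_i$ and $h_j$. In particular,
\[
HH^*(B)=HH^*(R)\otimes HH^*(k[z]/(z^2))
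\]
is finitely generated over $k[t_1,t_2,t_3]$. The differential has coefficients
in the radical of $B$, so this polynomial ring embeds in $HH^*(B)$, and the
Krull dimension is $3$. The local cohomology of $HH^*(B)$ is the tensor product
of the local cohomologies of the two factors.

For $R$, put $W=t_1f+t_2g$, so that $\partial\theta_1=W_x$ and
$\partial\theta_2=W_y$. Let $H_{a,b}$ be the cohomology at
$R_a[t_1,t_2]\otimes\bigwedge^b$, where $0\le a\le\sigma$ and $0\le b\le2$. Then
$HH^*(R)=\bigoplus H_{a,b}$ as a $k[t_1,t_2]$-module. Grade $H_{a,b}$ by
polynomial degree in $t_1,t_2$. An element of $H^l_\m(H_{a,b})$ of polynomial
degree $m$ has
\begin{equation}\label{wt}
\text{total degree }\ l+b+2m,\qquad\text{weight }\ a-b-em .
\end{equation}

\begin{lemma}\label{big}
The local cohomology of $HH^*(R)$ is nonzero in total degree $2d-2$.
\end{lemma}

\begin{proof}
Put $D=e+u-1$, and let $v_j$ be the class of $x^jy^{D-j}$ in $R_D$. The
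multiples of $f$ and $g$ in this degree give the relations
\[
v_{e+j}=-\alpha v_{u+j},\qquad v_j=-\alpha v_{d+j}\qquad(0\le j<u).
\]
So $v_u,\dots,v_{e-1}$ is a basis of $R_D$, with one element for each residue
class modulo $d$. Every $v_j$ is a nonzero multiple of the basis element in its
residue class.

The module $H_{D,0}$ is the quotient of $R_D[t_1,t_2]$ by the products of $W_x$
and $W_y$ with the monomials of degree $u$. Since $xW_x=-yW_y$ in $R[t_1,t_2]$,
the following products suffice:
\begin{align*}
y^uW_x&=(e-\alpha^2u)\,t_1v_{e-1}+\alpha d\,t_2v_{d-1},\\
x^{j+1}y^{u-1-j}W_x&=d\,t_1v_{e+j}+\alpha d\,t_2v_{d+j}\qquad(0\le j<u),\\
x^uW_y&=\alpha d\,t_1v_{2u}+(e-\alpha^2u)\,t_2v_u .
\end{align*}
All the coefficients are nonzero. For each $j=-1,0,\dots,u$ there is thus one
relation, linking $t_2$ times the basis element of residue $j$ to $t_1$ times
the basis element of residue $j+u\equiv j-3$.

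These values of $j$ are $d-1$ distinct residues, and $j\mapsto j-3$ is a
$d$-cycle. So the links form a directed path through all $d$ basis elements.
After reordering and rescaling, $H_{D,0}$ has generators $w_1,\dots,w_d$ and
relations $t_2w_c=t_1w_{c+1}$ for $1\le c<d$. Therefore
$\Hom_{k[t_1,t_2]}(H_{D,0},k[t_1,t_2])$ is free of rank one, generated by
$w_c\mapsto t_1^{d-c}t_2^{c-1}$.

The perfect pairings $R_a\times R_{\sigma-a}\to R_\sigma$ identify this module
with
\[
\{h\in R_{\sigma-D}[t_1,t_2]:hW_x=hW_y=0\}=H_{\sigma-D,2}.
\]
So $H_{\sigma-D,2}$ is free on one generator of polynomial degree $d-1$. Its
second local cohomology is nonzero in polynomial degree $d-3$. By \eqref{wt},
this has total degree $2d-2$.
\end{proof}

\begin{lemma}\label{small}
For every integer $c\ge1$, the local cohomology of $HH^*(R)$ of weight $c\sigma$
vanishes in positive total degree.
\end{lemma}

\begin{proof}
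Suppose that $H^l_\m(H_{a,b})$ is nonzero in polynomial degree $m$, with
$l+b+2m>0$ and $a-b-em=c\sigma$. Since $l,b\le2$, we have $m\ge-1$.

If $m\ge0$, then $a\le\sigma$ forces $(a,b,m)=(\sigma,0,0)$, and so $l\ge1$. If
$m=-1$, then $b\ge1$ and $c\sigma\le\sigma+e-1<2\sigma$. So $c=1$, and $(a,b)$
is $(e-1,1)$ or $(e,2)$.

A free module generated in polynomial degree $0$ has local cohomology only in
polynomial degrees $m\le-2$. It therefore suffices to show that $H_{e,2}$ and
$H_{e-1,1}$ are such modules, and that $H_{\sigma,0}=k$.

Since $R_{2e-1}=0$, we have $H_{e,2}=R_e[t_1,t_2]$. The other two modules are
the middle and right-hand cohomology of
\[
R_0[t_1,t_2]\xrightarrow{\ t_1\xi_1+t_2\xi_2\ }(R_{e-1})^{\oplus2}[t_1,t_2]
\xrightarrow{\ t_1\phi_1+t_2\phi_2\ }R_\sigma[t_1,t_2].
\]
Here $\xi_1=(-f_y,f_x)$ and $\xi_2=(-g_y,g_x)$, while
$\phi_1(v,v')=vf_x+v'f_y$ and $\phi_2(v,v')=vg_x+v'g_y$. We have
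\[
\phi_1(\xi_1)=\phi_2(\xi_2)=0,\qquad \phi_2(\xi_1)=-\phi_1(\xi_2)=J\ne0 .
\]
So $(R_{e-1})^{\oplus2}=k\xi_1\oplus k\xi_2\oplus(\ker\phi_1\cap\ker\phi_2)$.
The complex is thus the direct sum of the Koszul complex on $t_1,t_2$ and the
free module $(\ker\phi_1\cap\ker\phi_2)[t_1,t_2]$ placed in the middle. This
gives what we need.
\end{proof}

\begin{lemma}\label{Bweights}
We have $\reg HH^*(B)\ge2d-2$. The weight zero part of the local cohomology of
$HH^*(B)$ vanishes in positive total degree and is nonzero in total degree $0$.
\end{lemma}

\begin{proof}
For $k[z]/(z^2)$ the differential is $\partial\theta_3=2zt_3$. The weights of
$z,\theta_3,t_3$ are $-\sigma,\sigma,2\sigma$. In characteristic $2$, the
cohomology is free over $k[t_3]$ on $1,z,\theta_3,z\theta_3$. In other
characteristics it is $kz\oplus k[t_3]\oplus k[t_3]z\theta_3$.

In both cases the local cohomology lies in total degrees at most $0$ and in
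weights $-c\sigma$ with $c\ge1$. It contains a nonzero class of total degree $0$
and weight $-\sigma$. This class is $t_3^{-1}\theta_3$ in characteristic $2$,
and $z$ otherwise.

The first two assertions now follow from Lemmas \ref{big} and \ref{small}. For
the last, tensor the class just named with $J\in H^0_\m(H_{\sigma,0})$.
\end{proof}

\subsection*{The algebra $A$}

The part of the local cohomology of $HH^*(B)$ of positive total degree is
finite-dimensional. Choose a prime $N>2\sigma$, different from the
characteristic of $k$, that exceeds the absolute value of every weight occurring
in this part. Let $\Gamma\subset k^\times$ be the group of $N$th roots of unity.
Let $\gamma\in\Gamma$ act on elements of $B$ of weight $w$ as multiplication by
$\gamma^w$, and put
\[
A=B\rtimes\Gamma .
\]

The projection $s$ of $B$ onto its socle is a $\Gamma$-invariant symmetrizing
form. Hence $\sum_\gamma b_\gamma\gamma\mapsto s(b_1)$ is a symmetrizing form on
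$A$. The bimodule $M={}_AA_B$ is free on each side, and $M^\vee\cong{}_BA_A$.
Clearly $B$ is a $B$-bimodule summand of $A$. The multiplication
$A\otimes_BA\to A$ is split by
$1\mapsto N^{-1}\sum_\gamma\gamma\otimes\gamma^{-1}$. So $A$ and $B$ are
separably equivalent.

Since $\Gamma$ is abelian of order invertible in $k$, there is a standard
decomposition \cite{St,Wi}
\begin{equation}\label{skew}
HH^*(A)\cong\bigoplus_{\gamma\in\Gamma}HH^*(B,B\gamma)^\Gamma
\end{equation}
of modules over the subalgebra $HH^*(B)^\Gamma$.

\begin{lemma}
If $\gamma\ne1$, then $HH^j(B,B\gamma)=0$ for $j>0$.
\end{lemma}

\begin{proof}
Put $Q=k[x,y,z]$ and $(h_1,h_2,h_3)=(f,g,z^2)$. Let
\[
T=Q\otimes_{k[h_1,h_2,h_3]}Q=(Q\otimes Q)/(h_j\otimes1-1\otimes h_j:j=1,2,3).
\]
The ring $Q$ is free of finite rank over $k[h_1,h_2,h_3]$. So $T$ is a complete
intersection of dimension $3$, graded by ordinary degree, and the diagonal $Q$
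is a maximal Cohen--Macaulay $T$-module. The $h_j$ form a regular sequence on
$T$ and on $Q$, with quotients $B\otimes B$ and $B$. Hence
\[
HH^*(B,B\gamma)=\Ext^*_T(Q,B\gamma).
\]

The weights $e,e,-2\sigma$ of the $h_j$ are nonzero modulo $N$. So
$h_j-\gamma(h_j)$ is a nonzero scalar multiple of $h_j$. It follows that the
quotient of $T$ by the three elements $\gamma(v)\otimes1-1\otimes v$, for
$v=x,y,z$, is $B\gamma$. This quotient is Artinian, so the three elements form a
regular sequence. Thus $B\gamma$ has a finite free resolution over $T$.

Since $T$ is Gorenstein and $Q$ is maximal Cohen--Macaulay,
$\Ext_T^{>0}(Q,T)=0$. Dimension shifting along the finite free resolution gives
$\Ext^{>0}_T(Q,B\gamma)=0$.
\end{proof}

By \eqref{skew}, $HH^*(A)$ is the direct sum of $HH^*(B)^\Gamma$ and a
finite-dimensional module concentrated in degree $0$. It is therefore finitely
generated over its subring $k[t_1^N,t_2^N,t_3^N]$. Computing over this subring,
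the local cohomology of $HH^*(B)^\Gamma$ is the part of the local cohomology of
$HH^*(B)$ whose weight is divisible by $N$. By the choice of $N$ and
Lemma~\ref{Bweights}, this part vanishes in positive total degree and is nonzero
in total degree $0$. Hence
\[
\reg HH^*(A)=0,\qquad\reg HH^*(B)\ge2d-2 .
\]
Since $d$ can be arbitrarily large, Theorem~\ref{D} follows.\qed

\section{Proof of Theorem \ref{E}}

Let $H=k[a,b]/(a^p,b^p)$, with $a$ and $b$ primitive. Fix $n\ge2$. Let
$V=\Omega^n_Hk$ be the $n$th syzygy of the trivial module, and put
$\delta=\dim V$.

We first show that $H^{0,n-1}_\m H^*(H,V)\ne0$, using an argument from
\cite{BC2}. For $j\ge1$ we have $H^j(H,V)=\hat H^{j-n}(H,k)$, where $\hat H$
denotes Tate cohomology. Take $0\ne\xi\in\hat H^{-1}(H,k)$. Choose parameters
$t_1,t_2$ of degree $2$ in the Cohen--Macaulay ring $H^*(H,k)$. The elements
$t_1\xi$ and $t_2\xi$ lie in $H^1(H,k)$, and $t_2(t_1\xi)=t_1(t_2\xi)$. Since
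$t_1,t_2$ is a regular sequence, $t_1\xi\in t_1H^*(H,k)$. So $t_1\xi=0$ for
degree reasons. Likewise $t_2\xi=0$. Thus $\xi$ gives a nonzero $\m$-torsion
element of $H^{n-1}(H,V)$.

Choose a power $q>2\delta$ of $p$, and let
\[
L=\mathrm{Sym}(V)/(v^q:v\in V),
\]
with $V$ primitive. The action of $a$ and $b$ on $V$ extends to an action on $L$
by derivations. The smash product $L\#H$ is the restricted enveloping algebra of
the $p$-nilpotent restricted Lie algebra spanned by $a$, $b$ and the elements
$v^{p^j}$. So it is the group algebra of a unipotent finite group scheme
$\mathcal G$ of height one.

Grade $L\#H$ by degree in $V$, and call the induced grading on cohomology the
weight, taken to be nonnegative. Then
\[
H^*(L,k)={\textstyle\bigwedge}(V^*)\otimes P.
\]
Here $V^*$ has degree $1$ and weight $1$, and $P$ is a polynomial ring on
$\delta$ generators of degree $2$ and weight $q$. These generators are dual to
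the relations $v^q$, which are killed by derivations. So $H$ acts trivially on
$P$.

The multiplicative spectral sequence
$H^*(H,H^*(L,k))\Rightarrow H^*(\mathcal G,k)$ preserves weight. Since
$q>\delta$, each weight occurs in at most one row. So the spectral sequence
collapses, and
\[
H^*(\mathcal G,k)\cong\bigoplus_{j=0}^{\delta}
H^{*-j}\big(H,{\textstyle\bigwedge^j}V^*\big)\otimes P .
\]
This is an isomorphism of finitely generated modules over $H^*(H,k)\otimes P$,
the subring of weights divisible by $q$.

Since $H$ is local, $\bigwedge^\delta V^*$ is trivial and
$\bigwedge^{\delta-1}V^*\cong V$. The local cohomology of $P$ is nonzero in
total degree $-\delta$. So the summand with $j=\delta-1$ has nonzero local
cohomology in total degree $(n-1)+(\delta-1)-\delta$. Therefore
$\reg H^*(\mathcal G,k)\ge n-2$.\qed

\end{document}
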